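\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator*{\mean}{mean}
\DeclareMathOperator{\sgn}{sgn}

\title{Triple overlap of thin planks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Motzkin--Schmidt conjecture: among any $n$ points in the unit square, some three lie in a strip of width $o(1/n)$. The best previous bound was $(3/4+o(1))/n$. Dually, among many equal zones of fixed total width on the sphere, some three have a common point. The proof turns a sequence of counterexamples into a stationary limit and combines two mechanisms. Lines that cross at a small angle force holes, and the scarcity of holes makes the limit split into parallel packets at infinitely many scales. Each merging of packets destroys part of their periodicity, and without periodicity a triple overlap cannot be avoided.
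\end{abstract}

\maketitle

\section{Introduction}

The width of three points in the plane is the width of the thinnest strip, or plank, that contains them. Let $\Phi(n)$ be the least number such that any $n$ points in the unit square include three of width at most $\Phi(n)$. Cutting the square into parallel strips gives $\Phi(n)\le(2+o(1))/n$. Motzkin, in the early 1960s, and later W.~M.~Schmidt asked how much is gained by rotating the strip. Their conjecture is that $\Phi(n)=o(1/n)$; see \cite[\S11.2, Conjecture~5]{BMP}, \cite[\S7, Conjecture~1]{CPZ1} and, for the history, \cite{BG}.

The question is a relative of Heilbronn's triangle problem, in which width is replaced by area. For area, Roth proved the bound $o(1/n)$ in 1951 \cite{Roth1}, and later work \cite{Schmidt,Roth2,KPS,CPZ1,CPZ2} has reached $n^{-7/6+o(1)}$. These bounds do not transfer to width, because a triangle can have small area merely by being small.

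Beck \cite{Beck} proved the conjecture for sets with one point in each cell of a $\sqrt n\times\sqrt n$ grid. He announced the general case in 2002, but that argument had a gap, as reported in \cite{BG}. The best bounds so far are due to Bhowmick and Gottwald \cite{BG}:
\[
10^{-13}n^{-194/103}\le\Phi(n)\le\frac{3/4+o(1)}{n}.
\]
They also show that the conjecture is equivalent to a question of Carbery; see \cite{Carbery} for this circle of problems. We prove the conjecture.

\begin{theorem}\label{thm:main}
For every $\eps>0$ and all sufficiently large $n$, any $n$ points in the unit square include three that lie in a strip of width $\eps/n$.
\end{theorem}

\begin{remark}
The proof uses compactness and gives no rate of decay for $n\Phi(n)$. It does not settle the analogous problem for four or more points.
\end{remark}

The dual statement concerns overlap. A zone of width $w$ on the unit sphere consists of the points within spherical distance $w/2$ of a great circle; see \cite{BFVZ} for the multiplicity of arrangements of zones.

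\begin{theorem}\label{thm:zones}
For every $c>0$ and all sufficiently large $n$, among any $n$ zones of width $c/n$ on $S^2$ some three have a common point.
\end{theorem}

We borrow a notion from the work of Bakaev and Yehudayoff \cite{BY} on plank covers of a punctured disk. They sort the center lines of the planks by height and bend them until each curve lies a fixed distance above the curve two places below it. They call this flattening. We ask when straight lines can have this property without being bent.

\begin{definition}
A family of non-vertical lines is \emph{flat} if on every vertical line the heights of any three members span an interval of length at least $1$. In terms of the sorted heights, this says that $f_{i+2}(x)\ge f_i(x)+1$ for all $i$ and $x$.
\end{definition}

Two evenly spaced parallel families can form a flat family. The geometric part of our proof shows that a homogeneous flat family cannot do without parallel lines.

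\begin{theorem}\label{thm:stationary}
Consider a random flat family of lines whose law is invariant under all translations of the plane. Almost surely, the family is empty or contains two parallel lines.
\end{theorem}

Besides using flatness, our proof resembles that of \cite{BY} in the pruning of pairs and the following dichotomy: the thin region spanned by two planks that cross at a small angle is either met by other planks, which creates overlap, or is a hole. No statement of \cite{BY} is used as a black box.

As in the covering problem, the obstruction is one of integrality. A mass of $n$ spread uniformly over the square gives mass at most $\sqrt2\eps$ to every strip of width $\eps/n$, so the fractional version of Theorem~\ref{thm:main} is false. Counting pairs is not enough either. A conic in the projective plane of order $q$ has $q+1$ points, and no three of them are collinear. Finally, the points may cluster at many widely separated scales, and the scales may vary from place to place. Passing to a cluster can lose a constant factor in density, so a plain induction on scales does not close.

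\subsection{Proof sketch}

Suppose that there are arbitrarily large counterexamples. Point--line duality turns them into flat families with a positive density of lines.

\subsection*{\em Pruning and the limit (Sections~\ref{sec:prune} and~\ref{sec:limit})}
We delete pairs of very close points and show that few points are lost. We then look at the dual family from a random place on a random line and pass to a limit. Since the slopes live on many scales, we record only the ratios of their differences. Each pair of lines fixes a scale and determines a \emph{picture}, which is the flat family visible at that scale. The lines that look parallel in a picture form a \emph{packet}. A packet may open up into a picture at a finer scale.

\subsection*{\em Needles force holes (Sections~\ref{sec:needles} and~\ref{sec:packets})}
Two lines whose slopes differ by $u$ stay close along a needle of length about $1/u$, which no third line may cross. The needle therefore sits in a hole. In a stationary family without parallel lines, holes are so rare that some hole must contain about $1/u$ needles. We choose the needles so that such a stack has too many crossings. This proves Theorem~\ref{thm:stationary}. Close pairs and second moments go back to Schmidt and Roth \cite{Schmidt,Roth2}, and this step can be viewed as a stationary counterpart of Beck's theorem.

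It follows that no packet is a single line. We deduce that each line lies in an infinite tower of packets whose densities are positive and tend to zero.

\subsection*{\em Merging destroys periodicity (Sections~\ref{sec:merge} and~\ref{sec:end})}
The packets of a picture slide past each other. Except at the top of the tower they may not touch, since a line from a coarser picture would cross the resulting needle. Two packets can avoid touching for a positive proportion of shifts only if they have a periodic component. We measure this component by a normalized additive energy. A strict form of Young's inequality shows that the energy drops, on average, at each merging. Every packet is the result of infinitely many mergings, so its energy is zero. This is the contradiction.

\subsection{AI methodology}
The proofs and the text were produced by an AI system, Claude. They have not been checked with a proof assistant.

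\section{Pruning separates the points}\label{sec:prune}

Call a finite set $P\subset[0,1]^2$ \emph{$\delta$-free} if no closed strip of width $\delta$ contains three of its points. This section improves a hypothetical sequence of counterexamples.

\begin{proposition}[separated counterexamples]\label{prop:prune}
If Theorem~\ref{thm:main} is false, then there are $c>0$ and a sequence of triples $(P,\delta,L)$ such that $P$ is $\delta$-free,
\[
n=|P|\to\infty,\qquad n\delta\ge c,\qquad L\to\infty,
\]
and the points of $P$ have distinct first coordinates and mutual distances greater than $L\delta$.
\end{proposition}

We need a standard bound on reciprocal distances; compare \cite{Schmidt,BG}.

\begin{lemma}[directions repel]\label{lem:repel}
Let $p,q,r$ be distinct points of a $\delta$-free set $P$. The angle between the lines $pq$ and $pr$ is greater than $\delta/\norm{p-q}$. Consequently, if $|P|\ge3$ then every $p\in P$ satisfies
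\[
\sum_{q\in P\setminus\{p\}}\frac{\delta}{\norm{p-q}}\le\pi .
\]
\end{lemma}

\begin{proof}
If the angle is $\theta$, then the three points lie in a strip of width $\norm{p-q}\sin\theta$. This proves the first claim. It follows that the arcs of length $\delta/\norm{p-q}$ centered at the directions of the lines $pq$ are disjoint in $\R/\pi\Z$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:prune}]
For some $c>0$ there are $\delta$-free sets of arbitrarily large size $n$ with $\delta=2c/n$. After a small perturbation their first coordinates are distinct. Put $L=(\log n)^{1/3}$ and run the following procedure:
\begin{quote}
While two of the remaining points are at distance at most $L\delta$, delete both.
\end{quote}
It suffices to show that at least $n/2$ points survive when $n$ is large.

Otherwise, at least $n/4$ disjoint pairs are deleted. Among them there are $N\ge n/(28L)$ pairs whose directions are within $1/(2L)$ of a common direction $e$. Take one point from each of these pairs. By Lemma~\ref{lem:repel}, the line through any two of the chosen points makes an angle of at least $1/(2L)$ with $e$. Number the chosen points $p_1,\dots,p_N$ by their coordinates $z_1<\dots<z_N$ in the direction orthogonal to $e$. Then
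\[
\norm{p_i-p_j}\le3L|z_i-z_j| .
\]
For $k\le N/2$ we have $\sum_i(z_{i+k}-z_i)\le2k$, so Cauchy--Schwarz gives $\sum_i(z_{i+k}-z_i)^{-1}\ge N^2/(8k)$. Sum over $k$ and use Lemma~\ref{lem:repel} again:
\[
\frac{\delta N^2\log(N/2)}{24L}\le\pi N .
\]
This gives $\log n=O(L^2)$, which is false for large $n$.
\end{proof}

\section{Needles force holes}\label{sec:needles}

This section proves Theorem~\ref{thm:stationary}. We think of the horizontal coordinate $x$ as time, and identify the line $x\mapsto y+sx$ with the pair $(s,y)$. We call $s$ its slope and $y$ its height. Advancing time by $\tau$ acts by the shear
\[
S_\tau(s,y)=(s,y+\tau s).
\]
Families of lines are counting measures on the $(s,y)$-plane, with the vague topology. The flat families form a compact set. Flatness is preserved by shears, vertical translations, invertible affine changes of the slope, and passing to subfamilies.

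\subsection{Elementary geometry}

\begin{definition}
A \emph{needle} is an ordered pair $(p,q)$ of distinct members of a family with $|y_p-y_q|<1/2$. It is a \emph{$u$-needle} if also $|s_p-s_q|\le u$.
\end{definition}

In a flat family, each line is the first member of at most one needle.

\begin{lemma}[a needle clears a cone]\label{lem:cone}
If $(p,q)$ is a needle in a flat family and $r$ is a third member, then
\[
|s_r-s_p|\le2|s_q-s_p|\,|y_r-y_p| .
\]
\end{lemma}

\begin{proof}
Assume $s_r\ne s_p$. At the time when $p$ and $r$ cross, the vertical distance between $p$ and $q$ is at least $1$. It is also at most $\frac12+|s_q-s_p|\,|y_r-y_p|/|s_r-s_p|$.
\end{proof}

\begin{lemma}[a stack has too many crossings]\label{lem:stack}
Fix $c,M>0$. If $\ell$ is large enough, then there is no flat family of $N\ge c\ell$ lines with heights in $[0,\ell]$ in which every two members satisfy
\[
\frac1M\le|s_p-s_r|\le M(1+2|y_p-y_r|).
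\]
\end{lemma}

\begin{proof}
Let $4\le k\le N$. Sort the lines by height and form $\lfloor N/k\rfloor$ disjoint groups of $k$ consecutive lines. At least $N/(4k)$ of the groups have heights spanning at most $4k/c$. Let $p$ belong to such a group. The slopes are $1/M$-separated, so at least $k/2$ members $r$ of the group have $|s_p-s_r|\ge k/(8M)$. Thus, for some $C=C(c,M)\ge1$, at least $Nk/8$ ordered pairs $(p,r)$ satisfy
\[
k/C\le|s_p-s_r|\le Ck,\qquad|y_p-y_r|\le Ck .
\]
Each such pair is a needle during a time interval of length at least $1/(Ck)$ inside $[-2C^2,2C^2]$. The total length of these intervals is at least $N/(8C)$.

Now let $k$ run over the powers of a fixed integer larger than $4C^2$. Different values of $k$ give different pairs. For a fixed $p$, the intervals belonging to different $r$ are disjoint, so the total length over all $k$ is at most $4C^2N$. Hence there are at most $32C^3$ values of $k$, and $N$ is bounded.
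\end{proof}

\subsection{Holes are rare}

Suppose that Theorem~\ref{thm:stationary} is false. Keep only the lines with slopes in a suitable bounded interval, which we may take to be $[0,1]$. Condition on the family being nonempty and having no parallel lines, and pass to an ergodic component. The intensity of the resulting family is $\nu(ds)\,dy$, where $\nu$ has total mass $D\in(0,2]$. The next lemma is classical in the theory of line processes \cite{Davidson}.

\begin{lemma}[pair statistics]\label{lem:pairs}
For any translation-invariant property, the ordered pairs of distinct lines having that property have an intensity of the form $\kappa(ds,ds')\,dy\,dy'$. For the set of all pairs, $\kappa=\nu\otimes\nu$.
\end{lemma}

\begin{proof}
When $s\ne s'$, the translations of the plane act on $(y,y')$ as the full group of translations of $\R^2$. This gives the first claim. Let $N_J(x,y)$ count the lines with slope in $J$ that meet $\{x\}\times[y,y+1]$. Then
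\[
\E\,N_J(0,0)N_{J'}(x,y)=\kappa(J\times J')+g(x,y),
\]
where $g\ge0$ comes from the lines counted in both factors and $\int g(x,y)\,dy\le2$. Average over $(x,y)$ in a large square. By the mean ergodic theorem, the left side tends to $\nu(J)\nu(J')$.
\end{proof}

There are no parallel lines, so $\nu$ has no atoms. Fix intervals $J_1,J_2$ of positive $\nu$-measure at distance $2\Delta>0$. Call an interval of heights a \emph{hole} if, for $i=1$ or for $i=2$, it contains the height of no line with slope in $J_i$. By Lemma~\ref{lem:pairs}, the number of lines in $J_i\times[0,\ell]$ has mean and variance $\nu(J_i)\ell$. A given interval of length $\ell$ is therefore a hole with probability $O(1/\ell)$. The constants in this section may depend on $\nu$.

Let $u<\Delta$ and let $(p,q)$ be a $u$-needle. One of $J_1,J_2$ is at distance at least $\Delta$ from $s_p$. By Lemma~\ref{lem:cone}, the open interval of radius $\Delta/(2u)$ around $y_p$ is a hole. Cutting $[0,\ell]$ into intervals of length $\Delta/(4u)$, we obtain
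\begin{equation}\label{eq:rare}
\Prob\big(\text{some $u$-needle $(p,q)$ has }y_p\in[0,\ell]\big)\le C_1u^2\ell\qquad(\ell\ge1/u).
\end{equation}
At most two needles have $y_p\in[0,1)$. Computing the expected number of $u$-needles among them by Lemma~\ref{lem:pairs}, and using \eqref{eq:rare} with $\ell=1/u$, gives
\begin{equation}\label{eq:nu}
(\nu\otimes\nu)\{|s-s'|\le u\}\le2C_1u .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:stationary}}

Let $M$ be a large constant, let $\ell$ be much larger, and put
\[
u=\frac M\ell,\qquad v=\frac1{M\ell}.
\]
Say that $p$ is \emph{$h$-isolated} at a given time if no other line with slope within $v$ of $s_p$ is within vertical distance $h$ of $p$ at that time. Call $(p,q)$ \emph{tame} if $v<|s_p-s_q|\le u$ and $p$ is $2\ell$-isolated at the time when it crosses $q$. By Lemma~\ref{lem:pairs}, the heights of the tame pairs have intensity $\beta\,dy\,dy'$ for some number $\beta$.

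\medskip\noindent\emph{Step 1: there are many tame pairs.}
On average, $D\ell$ lines have height in $[0,\ell]$. By the pigeonhole principle, all but at most $\lceil1/u\rceil\le2\ell/M$ of these lines $p$ have a partner $q$ with $|s_p-s_q|\le u$ and $|y_p-y_q|\le\ell$. By \eqref{eq:nu}, on average at most $12C_1\ell/M$ of them fail to be $3\ell$-isolated at time $0$. Fix $M$ so that these two losses add up to at most $D\ell/2$.

If $p$ has a partner $q$ and is $3\ell$-isolated, then $|s_p-s_q|>v$. The two lines thus cross within time $\ell/v$. During this time, a line with slope within $v$ of $s_p$ moves by at most $\ell$ relative to $p$. So $(p,q)$ is tame. It follows that $2\beta\ell^2\ge D\ell/2$.

\medskip\noindent\emph{Step 2: the tame needles form a stack.}
Let $Z$ count the tame needles $(p,q)$ with $y_p\in[0,\ell]$. Step~1 and \eqref{eq:rare} give
\[
\E Z=\beta\ell\ge D/4,\qquad\Prob(Z>0)\le C_1M^2/\ell .
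\]
Hence some outcome has $Z\ge c\ell$, where $c>0$ does not depend on $\ell$.

Consider the first members of these needles, which are distinct. Each crosses its partner within time $1/(2v)$, and so is $\ell$-isolated at time $0$. Any two of them, $p$ and $r$, therefore satisfy $|s_p-s_r|>v$. They also satisfy $|s_p-s_r|\le u(1+2|y_p-y_r|)$. This is clear if $r$ is the partner of $p$, and otherwise it follows from Lemma~\ref{lem:cone}. After multiplying all slopes by $\ell$, we contradict Lemma~\ref{lem:stack}.\qed

\section{The limit and its pictures}\label{sec:limit}

From now until the end of Section~\ref{sec:contradiction}, we assume that Theorem~\ref{thm:main} is false and fix the sequence from Proposition~\ref{prop:prune}. We build a local limit in the spirit of Benjamini and Schramm \cite{BS}.

\subsection{The array}

Associate with $(s,t)\in P$ the line $x\mapsto(sx+t)/\delta$. These lines form a flat family, because three heights in a unit interval give three points in a strip of width at most $\delta$.

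Choose $x\in[0,1]$ and a \emph{root} in $P$ uniformly and independently. Label the lines by consecutive integers in the order of their heights at time $x$, giving the root the label $0$. Let $y_l$ be the height of line $l$ minus the height of the root. For $i\ne j$, record the ratios
\[
\rho_{ij}(l)=\frac{s_l-s_i}{|s_j-s_i|}\in[-\infty,\infty].
\]
The heights span at most $2/\delta\le2n/c$, so each gap $y_{l+1}-y_l$ has mean at most $2/c$. Along a subsequence, the finite-dimensional distributions therefore converge to those of a random \emph{array} $(y,\rho)$ indexed by $\Z$. Its heights are finite, $y_{l+2}\ge y_l+1$, and $\E y_1<\infty$. Its law is \emph{stationary}, that is, invariant under moving the root to the next label.

\begin{definition}
For $i\ne j$, the \emph{picture} $\omega_{ij}$ is the family of lines
\[
\omega_{ij}=\{(\rho_{ij}(l),\,y_l-y_i):\ \rho_{ij}(l)\text{ is finite}\},
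\]
with two marked members, $(0,0)$ and $(\pm1,y_j-y_i)$. A \emph{packet} of a picture is the set of all its labels with one given slope. Two pictures are \emph{equivalent} if they have the same labels and differ by a vertical translation and an increasing affine change of the slope. A picture is \emph{top} if it contains all labels.
\end{definition}

\begin{fact}\label{fact:pictures}
Almost surely, the following hold.
\begin{enumerate}[label=(\alph*)]
\item Every picture is flat.
\item Let $i\ne j$ be labels of a picture $\omega$. If they lie in different packets, then $\omega_{ij}$ is equivalent to $\omega$. If they lie in the same packet, then all labels of $\omega_{ij}$ lie in that packet.
\item The label sets of the pictures containing a given label are nested.
\item Every picture that contains a needle is top.
\end{enumerate}
\end{fact}

\begin{proof}
Almost surely, every finite part of the array is a limit of parts of the finite arrays. Statements (a)--(c) follow by passing to the limit. If $|y_i-y_j|<1/2$, then Lemma~\ref{lem:cone} gives $|\rho_{ij}(l)|\le2|y_l-y_i|$ for all $l\ne i,j$. So $\omega_{ij}$ is top, and (d) follows from (b).
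\end{proof}

By (b), there is at most one top picture up to equivalence.

\subsection{Shear invariance}

Let $\mathcal X$ be the space of flat families with two marked members $(0,0)$ and $(\pm1,h)$. Shears act on $\mathcal X$, and the sets $\{|h|\le R\}$ are compact.

\begin{lemma}[pictures are invariant in time]\label{lem:shear}
There is a finite measure $\Lambda$ on $\{h=0\}\subset\mathcal X$ such that, for every Borel $F\ge0$ and every $R>0$,
\begin{equation}\label{eq:shear}
\E\sum_{j\ne0,\ |y_j|\le R}F(\omega_{0j})=\int\!\int_{-R}^RF(S_\tau\omega)\,d\tau\,d\Lambda(\omega).
\end{equation}
\end{lemma}

\begin{proof}
The measure $\E\sum_{j\ne0}\delta_{\omega_{0j}}$ is finite on each set $\{|h|\le R\}$. Every shear orbit meets $\{h=0\}$ exactly once, so it suffices to show that this measure is shear invariant.

Let $F$ be continuous, vanish for $|h|>R$, and depend only on the marks and on the members in a bounded part of the $(s,y)$-plane. Such functions determine the measure. Both $\sum_jF(\omega_{0j})$ and $\sum_jF(S_\tau\omega_{0j})$ are bounded continuous functions of finitely many entries of the array. We may thus compare their expectations in the finite model. There the first expectation is
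\[
\frac1n\sum_{p\ne q}\int_0^1F(\omega_{pq}(x))\,dx,\qquad\text{and}\qquad S_\tau\omega_{pq}(x)=\omega_{pq}\Big(x+\frac{\tau\delta}{|s_p-s_q|}\Big).
\]
A pair contributes to one of the two expectations only if its heights differ by at most $R+|\tau|$ at some $x\in[0,1]$. For such a pair,
\[
L\delta<\norm{p-q}\le2|s_p-s_q|+(R+|\tau|)\delta ,
\]
so eventually the time shift is at most $3|\tau|/L$. For each $p$ and each real $x$, only $O(R+1)$ points $q$ have $F(\omega_{pq}(x))\ne0$. The two expectations therefore differ by $O(\norm F_\infty(R+1)|\tau|/L)$, which tends to zero.
\end{proof}

\begin{lemma}[transfer from the top]\label{lem:transfer}
For a shear-invariant Borel set $\mathcal Z\subset\mathcal X$, the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $\Lambda(\mathcal Z)=0$.
\item Almost surely, no picture lies in $\mathcal Z$.
\item Almost surely, no top picture lies in $\mathcal Z$.
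\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:shear} and stationarity, (i) implies (ii). Clearly (ii) implies (iii). To see that (iii) implies (i), use \eqref{eq:shear} with $R=1/4$ and Fact~\ref{fact:pictures}(d).
\end{proof}

\subsection{Densities and correlations}

Write $\mean_xg(x)=\lim_{R\to\infty}\frac1{2R}\int_{-R}^Rg$. Fix a continuous probability density $\psi$ with compact support in $(-\frac14,\frac14)$. For sets of labels $A,B$, put $f_A(y)=\sum_{l\in A}\psi(y-y_l)$ and, when the limits exist,
\[
m(A)=\lim_{R\to\infty}\frac{\#\{l\in A:|y_l|\le R\}}{2R},\qquad\gamma_{AB}(h)=\mean_yf_A(y+h)f_B(y).
\]
We use the same notation for subfamilies of any flat family. Flatness gives $m(A)\le2$ and $f_A\le C_0:=2\max\psi$. It also makes $f_A$ uniformly continuous.

The array has the usual \emph{suspension}. Weight its law by $y_1$ and move the origin of the height axis to a uniform point of $[0,y_1]$. This gives a finite measure that is invariant under vertical translations and whose Palm measure is the law of the array.

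Call a random set of labels \emph{equivariant} if it is chosen by a measurable rule that does not refer to the position of the root. Let $\mathcal I$ be the $\sigma$-algebra of events that are invariant under moving the root.

\begin{fact}\label{fact:ergodic}
Let $A,B$ be equivariant sets. Almost surely, the following hold.
\begin{enumerate}[label=(\alph*)]
\item $m(\Z)>0$ and $m(A)=m(\Z)\,\Prob(0\in A\mid\mathcal I)$. In particular, $m(A)>0$ if $A\ne\varnothing$.
\item $\gamma_{AB}(h)$ exists for all $h$, and $\mean_h\gamma_{AB}(h)=m(A)m(B)$.
\end{enumerate}
\end{fact}

Part (a) is Birkhoff's theorem applied to the gaps and to the indicator of $A$. For (b), Birkhoff's theorem identifies $\gamma_{AB}$ with a correlation function on an ergodic component of the suspension, and the mean ergodic theorem computes its mean.

\section{Packets have positive density}\label{sec:packets}

Here we use Theorem~\ref{thm:stationary} to find the structure of the limit.

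\begin{definition}
A picture, or any flat family, is \emph{regular} if each of its packets has a positive density and any two packets, equal or not, satisfy the conclusion of Fact~\ref{fact:ergodic}(b).
\end{definition}

A shear only translates each packet, so regularity is shear invariant.

\begin{proposition}[the tower]\label{prop:tower}
Almost surely, every picture is regular, and the pictures containing the root form, up to equivalence, an infinite sequence $\omega^0,\omega^1,\dots$. Their label sets $A_k$ satisfy the following.
\begin{enumerate}[label=(\alph*)]
\item $A_0=\Z$, and $A_{k+1}$ is the packet of the root in $\omega^k$.
\item The density $m_k:=m(A_k)$ is the sum of the densities of the packets of $\omega^k$.
\item $m_k$ decreases strictly to $0$, and $\E\#\{k:m_k\ge\eta\}<\infty$ for every $\eta>0$.
\item For every bounded Borel function $\varphi$ of two multisets of heights that is invariant under their common translation,
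\[
\E\,\varphi(A_{k+1},A_k)=\E\sum_{B\text{ packet of }\omega^k}\frac{m(B)}{m_k}\,\varphi(B,A_k).
\]
\end{enumerate}
\end{proposition}

\subsection{Averaged densities}

We do not yet know that packets have densities, so we begin with a substitute. For a flat family $\omega$ and a bounded interval $J$, let $X_R(\omega,J)$ be the number of members in $J\times[-R,R]$, divided by $2R$. For $R\ge1$ it is at most $3$.

Consider the countably many variables $X_R(\omega_{ij},J)$, where $J$ is $\{0\}$, $[0,1]$ or $[-1,0]$. By weak compactness in $L^2$ and Mazur's lemma, there are finitely supported probability measures $\theta_N$ on $[N,\infty)$ such that
\[
d_\omega(J):=\lim_{N\to\infty}\int X_R(\omega,J)\,d\theta_N(R)
\]
exists almost surely in all these cases. A shear or a vertical translation changes $X_R(\omega,J)$ by $O(1/R)$, so it affects neither the existence nor the value of $d_\omega(J)$. By Fact~\ref{fact:pictures}(b), almost surely $d_\omega([s,s'])$ exists for every picture $\omega$ and any two of its slopes $s\le s'$.

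\begin{lemma}[distinct slopes have mass between them]\label{lem:between}
Almost surely, $d_\omega([s,s'])>0$ for every picture $\omega$ and any two of its slopes $s<s'$.
\end{lemma}

\begin{proof}
Let $J_\omega$ be the closed interval between the two marked slopes, and let $\mathcal Z=\{d_\omega(J_\omega)=0\}$. This set is shear invariant, and we need to show that $\Lambda(\mathcal Z)=0$.

Let $V$ be the set of $j\ne0$ with $|y_j|\le R/2$ and $\omega_{0j}\in\mathcal Z$, so that $\E|V|=R\Lambda(\mathcal Z)$. If $j,l\in V$ and $\rho_{0j}(j)=\rho_{0l}(l)$, then either $\rho_{0j}(l)\in J_{\omega_{0j}}$ or $\rho_{0l}(j)\in J_{\omega_{0l}}$. So at least $|V|^2/4$ ordered pairs $(j,l)\in V^2$ have $\rho_{0j}(l)\in J_{\omega_{0j}}$. For such a pair, shear $\omega_{0j}$ until line $j$ has height zero. Line $l$ then has height in $[-R,R]$. Taking expectations and using \eqref{eq:shear},
\[
\frac{R^2\Lambda(\mathcal Z)^2}4\le R\int_{\mathcal Z}2R\,X_R(\omega,J_\omega)\,d\Lambda .
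\]
Divide by $R^2$ and average over $\theta_N$. The right side tends to zero by bounded convergence.
\end{proof}

\subsection{No line is single}

Call a member of a family \emph{single} if no other member has its slope.

\begin{lemma}[no single lines]\label{lem:single}
Almost surely, no picture has a single member.
\end{lemma}

\begin{proof}
Suppose otherwise. We construct a counterexample to Theorem~\ref{thm:stationary}.

\medskip\noindent\emph{Step 1: normalize the slopes.}
Define the \emph{rank} of a single member $p$ of $\omega$ by
\[
r(p)=\sup\{d_\omega([s_q,s_p]):q\in\omega,\ s_q\le s_p\}\in[0,2],
\]
provided that these averaged densities exist. Ranks are unchanged by shears and by equivalence. If $p,p'$ are single members of a picture and $s_p<s_{p'}$, then Lemma~\ref{lem:between} gives
\[
r(p')=r(p)+d_\omega([s_p,s_{p'}])>r(p).
\]
For rational $\alpha<\beta$ and $\eta>0$, let $T(\omega)$ be the set of single members with rank in $(\alpha,\beta)$. Call $\omega$ \emph{admissible} if the slopes in $T(\omega)$ are bounded and $T(\omega)$ has a density that is at least $\eta$. In this case, normalize the slopes of $T(\omega)$ by the increasing affine map that makes their infimum $0$ and their supremum $1$. Admissibility, membership in $T(\omega)$ and the normalized slopes are all unchanged by shears and by equivalence.

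By Lemma~\ref{lem:transfer}, with positive probability there is a top picture with a single member. The single members of the top picture form an equivariant set, so it then has infinitely many. Take three of them, and choose $(\alpha,\beta)$ to contain only the middle one of their ranks. Then $T$ is nonempty and has bounded slopes, and by Fact~\ref{fact:ergodic}(a) it has positive density. We can thus fix $\alpha,\beta,\eta$ so that an admissible picture exists with positive probability.

\medskip\noindent\emph{Step 2: a vertically stationary family.}
By Fact~\ref{fact:pictures}(b) and (c), a label is single in at most one picture up to equivalence. So the sets $T(\omega)$ of inequivalent pictures are disjoint, and there are at most $2/\eta$ admissible pictures.

In the suspension, regard each admissible $T(\omega)$ as a family in $[0,1]\times\R$, with its normalized slopes and its actual heights. Let $Q$ be the integral of $\sum_\omega\delta_{T(\omega)}$, where the sum is over the admissible equivalence classes. This is a finite nonzero measure on flat families, and it is invariant under vertical translations. Its intensity has the form $\nu(ds)\,dy$ with $\nu\ne0$.

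Two labels $0\ne j$ lie in a common admissible $T(\omega)$ if and only if $\omega_{0j}$ is admissible and both of its marked members lie in $T(\omega_{0j})$. This condition is shear invariant, and so are the two normalized slopes, which are distinct. By the Palm formula and \eqref{eq:shear}, the ordered pairs of distinct members have $Q$-intensity
\[
\kappa(ds,ds')\,dy\,dy',\qquad\text{where }\kappa\{s=s'\}=0 .
\]

\medskip\noindent\emph{Step 3: average over time.}
Let $Q_*$ be a weak limit point of $\frac1R\int_0^R(S_\tau)_*Q\,d\tau$ as $R\to\infty$. It is invariant under shears and vertical translations, that is, under all translations of the plane. Shears preserve the two intensities found in Step~2. The intensities also pass to the limit, because a flat family has boundedly many members in each compact set. So $Q_*$ gives positive mass to nonempty families and no mass to families with parallel lines. This contradicts Theorem~\ref{thm:stationary}.
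\end{proof}

\begin{lemma}[regularity]\label{lem:regular}
Almost surely, every packet has positive averaged density and every picture is regular.
\end{lemma}

\begin{proof}
Every packet contains two labels $i\ne j$, and hence all labels of $\omega_{ij}$. By Lemma~\ref{lem:between}, its averaged density is positive. The averaged densities of disjoint packets sum to at most $2$. When a top picture exists, we can therefore list its packets in decreasing order of averaged density, breaking ties by slope. Each entry of this list is an equivariant set, so the top picture is regular by Fact~\ref{fact:ergodic}. Now apply Lemma~\ref{lem:transfer}.
\end{proof}

Applying Fact~\ref{fact:ergodic}(a) to the same list shows that the densities of the packets of a top picture sum to $m(\Z)$.

\subsection{Few pictures have a dense root packet}

For a regular picture containing the root, let $m^\circ(\omega)$ be the density of the packet of the root, and let $\mu(\omega)>0$ be the sum of the densities of the other packets. On $\mathcal X$, the root is the first marked member. Both quantities are shear invariant.

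\begin{lemma}[dense packets produce needles]\label{lem:finite}
For $\eta>0$, the expected number of inequivalent pictures that contain the root and have $m^\circ\ge\eta$ is at most $2/\eta$.
\end{lemma}

\begin{proof}
For $\eps\ge0$, put $\varphi_\eps=\mu^{-1}\1_{\{m^\circ\ge\eta,\ \mu>\eps\}}$. Fix $\eps>0$. Let $F$ be $\varphi_\eps$ times the indicator that the second marked member forms a needle with some member of the root packet.

The open unit intervals centered at the heights of the root packet cover each point at most twice. Their union therefore has lower density at least $m^\circ/2$, and
\[
\liminf_{R\to\infty}\frac1{2R}\int_{-R}^RF(S_\tau\omega)\,d\tau\ge\frac\eta2\,\varphi_\eps(\omega).
\]
On the other hand, by Fact~\ref{fact:pictures}(d), $F(\omega_{0j})$ vanishes unless $\omega_{0j}$ is top. The labels $j$ for which $\omega_{0j}$ is top have density equal to the value of $\mu$ on the top picture. Thus
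\[
\limsup_{R\to\infty}\frac1{2R}\sum_{j\ne0,\ |y_j|\le R}F(\omega_{0j})\le1 .
\]
These averages are at most $3/\eps$, so \eqref{eq:shear} gives $\int\varphi_\eps\,d\Lambda\le2/\eta$. By monotone convergence, the same bound holds for $\eps=0$.

Finally, each picture counted in the lemma contributes at least $1$ to
\[
\liminf_{R\to\infty}\frac1{2R}\sum_{j\ne0,\ |y_j|\le R}\varphi_0(\omega_{0j}),
\]
through its labels $j$ outside the root packet. Fatou's lemma and \eqref{eq:shear} finish the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:tower}}

The pictures containing the root are nested, and a smaller one lies in the root packet of a larger one. By Lemmas~\ref{lem:regular} and~\ref{lem:finite}, only finitely many of them are larger than a given one. By Lemma~\ref{lem:single}, there is no smallest one. They thus form an infinite decreasing sequence. Part (a) follows because each label $j\ne0$ belongs to $\omega_{0j}$.

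By stationarity, every label has such a tower. We can therefore define partitions of $\Z$ by starting from $\Pi_0=\{\Z\}$ and splitting each class of $\Pi_k$ into the packets of its picture to form $\Pi_{k+1}$. Any two classes of $\Pi_k$ are ordered by slope in the picture in which they separate. As in Lemma~\ref{lem:regular}, the classes of each $\Pi_k$ can be listed so that every entry is an equivariant set. Part (b) now follows from Fact~\ref{fact:ergodic}(a). Part (c) follows from (b) and Lemma~\ref{lem:finite}.

For (d), condition on $\mathcal I$ and use Fact~\ref{fact:ergodic}(a) once more. Both sides are equal to
\[
\E\sum_{A\in\Pi_k}\ \sum_{B\in\Pi_{k+1},\,B\subset A}\frac{m(B)}{m(\Z)}\,\varphi(B,A).
\]
\qed

\section{Merging destroys periodicity}\label{sec:merge}

\begin{definition}
Let $A$ be a subfamily of a flat family with $m(A)>0$, such that $\gamma_{AA}$ exists and has mean $m(A)^2$. Its \emph{energy} and \emph{normalized energy} are
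\[
U(A)=\mean_h\big(\gamma_{AA}(h)-m(A)^2\big)^2,\qquad a(A)=\frac{U(A)}{m(A)^3}.
\]
\end{definition}

The mean exists by Wiener's lemma, since $\gamma_{AA}$ is continuous and positive definite. From $0\le\gamma_{AA}\le C_0m(A)$ we get $0\le a(A)\le C_0$. A sparse arithmetic progression has normalized energy of order $1$. The goal of this section is the following statement.

\begin{proposition}[packets have no energy]\label{prop:energy}
Almost surely, $U(A_k)=0$ for all $k$.
\end{proposition}

\subsection{A strict form of Young's inequality}

On a torsion-free discrete group, Young's inequality is nearly tight only for functions that are close to point masses \cite{Fournier,CC}. We need a weighted version of this phenomenon, and we derive it from the order of the real line.

\begin{lemma}[strict Young inequality]\label{lem:young}
Let $\pi$ be a probability measure on a countable set $S\subset\R$, and let $a:S\to[0,\infty)$. Then
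\[
\sum_{\substack{s_1,\dots,s_4\in S\\ s_1+s_2=s_3+s_4}}\ \prod_{i=1}^4\big(a(s_i)\pi(s_i)^3\big)^{1/4}\le\sum_{s\in S}\pi(s)a(s)\Big(1-\frac{1-\pi(s)}{32}\Big).
\]
\end{lemma}

\begin{proof}
For a quadruple in the sum, write $a_i=a(s_i)$, $\pi_i=\pi(s_i)$ and
\[
e=\sgn(s_3s_4-s_1s_2)=\sgn\big((s_3-s_1)(s_4-s_1)\big)=\sgn\big((s_3-s_1)(s_2-s_3)\big).
\]
Put $\lambda=4/3$. The summand is the geometric mean of the eight numbers
\[
\begin{array}{llll}
\lambda^{-e}a_1\pi_1\pi_3\pi_4,&\lambda^{-e}a_2\pi_2\pi_3\pi_4,&\lambda^{e}a_3\pi_3\pi_1\pi_2,&\lambda^{e}a_4\pi_4\pi_1\pi_2,\\[3pt]
\lambda^{e}a_1\pi_1\pi_2\pi_3,&\lambda^{e}a_2\pi_2\pi_1\pi_4,&\lambda^{-e}a_3\pi_3\pi_4\pi_1,&\lambda^{-e}a_4\pi_4\pi_3\pi_2 .
\end{array}
\]
Bound it by their arithmetic mean. By symmetry, the four entries in a row have the same sum over all quadruples. Three coordinates of a quadruple determine the fourth, so the left side of the lemma is at most
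\[
\sum_s\pi(s)a(s)\,\frac{\E\lambda^{e_1}+\E\lambda^{e_2}}2 .
\]
Here $Y,Y'$ are independent with law $\pi$, and
\[
e_1=-\sgn\big((Y-s)(Y'-s)\big),\qquad e_2=\sgn\big((Y'-s)(Y-Y')\big).
\]

Fix $s$. Let $b=\Prob(Y<s)$, $c=\Prob(Y>s)$, $z=b+c=1-\pi(s)$, and $t=\Prob(Y=Y'\ne s)$. Then
\begin{align*}
\Prob(e_1=1)&=2bc,&\Prob(e_1=-1)&=b^2+c^2,\\
\Prob(e_2=1)&=\tfrac12(b^2+c^2-t),&\Prob(e_2\ne0)&=z-t .
\end{align*}
The sums $p_\pm=\Prob(e_1=\pm1)+\Prob(e_2=\pm1)$ therefore satisfy
\[
p_+\le\tfrac12z^2+bc\le\tfrac34z,\qquad p_--p_+=z-2bc\ge\tfrac12z .
\]
Consequently,
\[
\E\lambda^{e_1}+\E\lambda^{e_2}=2+\frac{p_+}{12}-\frac{p_--p_+}4\le2-\frac z{16}.\qedhere
\]
\end{proof}

\subsection{One merging}

Let $\omega$ be a regular flat family. Write $B_s$ for its packet of slope $s$, and put $m(\omega)=\sum_sm(B_s)$.

For any finitely many slopes, the matrix of functions $\gamma_{ss'}:=\gamma_{B_sB_{s'}}$ is continuous and positive definite. By Bochner's theorem, $\gamma_{ss'}(h)=\int e^{ih\xi}\,d\sigma_{ss'}(\xi)$ for complex measures whose atoms satisfy
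\[
|\sigma_{ss'}\{\xi\}|^2\le\sigma_{ss}\{\xi\}\,\sigma_{s's'}\{\xi\},\qquad\sigma_{ss'}\{0\}=m(B_s)m(B_{s'}).
\]
Wiener's lemma and Cauchy--Schwarz give
\begin{equation}\label{eq:wiener}
\mean_h\big(\gamma_{ss'}(h)-m(B_s)m(B_{s'})\big)^2=\sum_{\xi\ne0}|\sigma_{ss'}\{\xi\}|^2\le U(B_s)^{1/2}U(B_{s'})^{1/2}.
\end{equation}

If $A'\subset A$, then $0\le\gamma_{AA}-\gamma_{A'A'}\le2C_0(m(A)-m(A'))$, and so
\begin{equation}\label{eq:lipschitz}
|U(A)-U(A')|=O\big(m(A)-m(A')\big).
\end{equation}
We may thus define $U(\omega)$ as the limit of $U(A)$ as $A$ increases through finite unions of packets, and set $a(\omega)=U(\omega)/m(\omega)^3$. The convergence is uniform over the shears of $\omega$. By Proposition~\ref{prop:tower}(b) and \eqref{eq:lipschitz}, we have $m(\omega^k)=m_k$ and $a(\omega^k)=a(A_k)$.

\begin{lemma}[sliding lowers the energy]\label{lem:slide}
For a regular flat family $\omega$, put $\pi(s)=m(B_s)/m(\omega)$. Then
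\[
\limsup_{R\to\infty}\frac1{2R}\int_{-R}^Ra(S_\tau\omega)\,d\tau\le b(\omega):=\sum_s\pi(s)\,a(B_s)\Big(1-\frac{1-\pi(s)}{32}\Big).
\]
\end{lemma}

\begin{proof}
Let $A$ be a finite union of packets. The correlation function of $S_\tau A$ is $\sum_{s,s'}\gamma_{ss'}(h-\tau(s-s'))$, where $s,s'$ run over the slopes of $A$. Hence
\[
U(S_\tau A)=\sum_{\xi\ne0}\Big|\sum_{s,s'}\sigma_{ss'}\{\xi\}\,e^{-i\xi\tau(s-s')}\Big|^2 .
\]
The expanded series converges absolutely and uniformly in $\tau$. Averaging over $\tau$ leaves only the terms with equal differences of slopes. By Cauchy--Schwarz and \eqref{eq:wiener},
\[
\mean_\tau U(S_\tau A)=\sum_{s_1+s_2=s_3+s_4}\ \sum_{\xi\ne0}\sigma_{s_1s_3}\{\xi\}\,\overline{\sigma_{s_4s_2}\{\xi\}}\le\sum_{s_1+s_2=s_3+s_4}\ \prod_{i=1}^4U(B_{s_i})^{1/4}.
\]
Since $U(B_s)=m(\omega)^3a(B_s)\pi(s)^3$, Lemma~\ref{lem:young} bounds this by $m(\omega)^3b(\omega)$. Now let $A$ increase.
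\end{proof}

\subsection{Proof of Proposition~\ref{prop:energy}}

Let $F$ be a bounded Borel function of a picture and its root that depends neither on the second mark nor on the scale of the slopes. The picture $\omega_{0j}$ is equivalent to $\omega^k$ exactly when $j\in A_k\setminus A_{k+1}$, and $m_k\to0$. So \eqref{eq:shear} and bounded convergence give
\begin{equation}\label{eq:average}
\E\sum_k(m_k-m_{k+1})F(\omega^k)=\lim_{R\to\infty}\int\frac1{2R}\int_{-R}^RF(S_\tau\omega)\,d\tau\,d\Lambda(\omega).
\end{equation}

\medskip\noindent\emph{Step 1: the loss along the tower.}
Fix $0<\eta'<\eta$ and $\eps>0$. The function
\[
W=\mu^{-1}\1_{\{\eta'\le m<\eta,\ \mu>\eps\}}
\]
is shear invariant, and so is $b$. By Lemma~\ref{lem:slide} and Fatou's lemma, the right side of \eqref{eq:average} is no larger for $F=Wa$ than for $F=Wb$. Since $\mu(\omega^k)=m_k-m_{k+1}$, letting $\eps\to0$ gives
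\[
\E\sum_{k:\,\eta'\le m_k<\eta}a(\omega^k)\le\E\sum_{k:\,\eta'\le m_k<\eta}b(\omega^k).
\]
Both sides are finite by Proposition~\ref{prop:tower}(c). Write
\[
a_k=a(A_k),\qquad g_k=a_{k+1}\Big(1-\frac{m_{k+1}}{m_k}\Big)\ge0 .
\]
By Proposition~\ref{prop:tower}(d), we may replace $b(\omega^k)$ by $a_{k+1}-g_k/32$.

Let $k(\eta)$ be the first index with $m_k<\eta$, and put $H(\eta)=\E\,a_{k(\eta)}$. The sum of the differences $a_{k+1}-a_k$ telescopes, and we obtain
\begin{equation}\label{eq:loss}
H(\eta')-H(\eta)\ge\frac1{32}\,\E\sum_{k:\,\eta'\le m_k<\eta}g_k .
\end{equation}
Thus $H$ is non-increasing. Since $0\le H\le C_0$, it also follows that $\sum_kg_k<\infty$ almost surely.

\medskip\noindent\emph{Step 2: finite loss forces zero energy.}
For $t\in(m_{k+1},m_k]$ we have $a_{k(t)}=a_{k+1}$. This interval occupies at most a fraction $1-m_{k+1}/m_k$ of any interval $[0,\eta]$. Hence, for $\eta\le m_0$,
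\[
\frac1\eta\int_0^\eta a_{k(t)}\,dt\le\sum_{k\ge k(\eta)-1}g_k .
\]
All the densities $m_k$ are positive, so $k(\eta)\to\infty$ as $\eta\to0$, and the right side tends to zero. By bounded convergence, $\frac1\eta\int_0^\eta H\to0$. A non-negative, non-increasing function with this property vanishes identically. Every index $k$ equals $k(t)$ for some rational $t>0$, so almost surely $a_k=0$ for all $k$.\qed

\section{Triple overlap}\label{sec:end}

\subsection{From zero energy to a thin triple}\label{sec:contradiction}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We continue with the limit built from a sequence of counterexamples. By Proposition~\ref{prop:energy} and \eqref{eq:shear}, the root packet $B_0$ has zero energy for $\Lambda$-almost every $\omega$. Let $B_s$, with $s=\pm1$, be the packet of the second marked member. Both packets have positive density. By \eqref{eq:wiener}, the set of $h$ with $\gamma_{0s}(h)=0$ has density zero.

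If $\gamma_{0s}(\tau s)>0$, then $S_\tau\omega$ contains a needle, because $\psi$ is supported in $(-\frac14,\frac14)$. So, when $F$ is the indicator of having no needle, the right side of \eqref{eq:average} is zero. It follows that $\omega^1$ contains a needle almost surely. But $\omega^1$ is not top, which contradicts Fact~\ref{fact:pictures}(d).
\end{proof}

\subsection{From points to zones}

\begin{proof}[Proof of Theorem~\ref{thm:zones}]
Any two zones meet, so we may assume that the zones are distinct. After permuting the coordinates, at least $n/3$ of their great circles have a normal vector of the form $(s,t,1)$ with $|s|,|t|\le1$. By Theorem~\ref{thm:main}, three of these vectors are within distance $o(1/n)$ of a line in the plane $x_3=1$. Let $x$ be a unit vector orthogonal to the plane spanned by this line and the origin. Its inner product with each of the three vectors is $o(1/n)$. For large $n$, the point $x$ therefore lies in the three corresponding zones.
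\end{proof}

\end{document}
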